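\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[nameinlink,capitalize]{cleveref}
\crefname{equation}{}{}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The Mumford form and a superconformal resultant}
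\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct holomorphic differential forms on smooth compactifications of the moduli space of genus $g$ curves with level $\ell$ structure. The main result is that the geometric genus is positive for every level $\ell\geq2$ and every even $g\geq16$. For $\ell\geq 3$ and every $g\geq6$, we obtain nonzero forms in all odd degrees from $2g-1$ to $3g-3$. The forms are built from the Mumford form, theta series of lattices of rank four, and a superconformal extension of the resultant of two abelian differentials.
\end{abstract}

\tableofcontents

\section{Introduction}

The number $13$, half of the critical dimension of the bosonic string, is the weight of a volume form on the moduli space of curves. If $\lambda$ is the Hodge line bundle and $\delta$ is the boundary of $\Mb_g$, then by \cite{Mum77,HM82}
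\begin{align*}
K_{\Mb_g}\cong\lambda^{13}(-2\delta).
\end{align*}
Manin \cite{Man86} proposed to understand this isomorphism and its super version through the Virasoro and Neveu-Schwarz algebras, and Maxwell \cite{Max22} carried this out on the super Sato Grassmannian. The resulting Mumford form $\mu$ is a volume form with two defects: it takes values in $\lambda^{-13}$, and it has a double pole on the boundary. A holomorphic volume form requires a modular form of weight exactly $13$ which cancels this pole.

Sections of high powers of the canonical bundle have been studied since the work of Harris and Mumford \cite{HM82}; see \cite{BG26,Far26} for recent progress. Those methods do not control which power occurs, and much less is known about holomorphic forms themselves. On the pointed spaces $\Mb_{g,n}$, they were classified in degrees at most $18$ in \cite{CLPW25}, and the examples in genus one and two were used in \cite{Are24} to produce non-tautological cycles. A volume form on a universal Picard variety of genus $10$ appears in \cite{CH26}. For covers of $\M_g$, vanishing results for $1$-forms are proved in \cite{FNPT22}.

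The purpose of this paper is to construct holomorphic forms in unbounded genus, without marked points, at every nontrivial level. Let $\M_g[\ell]$ be the moduli space of curves with a symplectic basis of $H_1(C,\ZZ/\ell)$, and let $M_g[\ell]$ be any smooth projective model of its coarse space. We prove that
\begin{align*}
H^0\big(M_g[\ell],\Omega^{3g-3}\big)&\neq0 &&\text{for $\ell\geq2$ and even $g\geq16$,}\\
H^0\big(M_g[\ell],\Omega^{k}\big)&\neq0 &&\text{for $\ell\geq3$, $g\geq6$, and odd $k$ with $2g-1\leq k\leq 3g-3$.}
\end{align*}
At level two, a volume form already exists on a cover of degree at most two of a moduli space of spin curves, that is, of a component of the reduced space of supermoduli space. By a theorem of Weissauer \cite{Wei83}, the only positive degrees up to $3g-3$ in which a Siegel modular variety can have holomorphic forms are $g$, $2g-1$, and $3g-3$. So the forms of the intermediate degrees are not pulled back by the Torelli map.

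The construction follows the decomposition
\begin{align*}
13=12-1+2.
\end{align*}
The resultant of two abelian differentials $p_1,p_2$ has weight $12$. Adding an odd differential $\eta$ gives a map from the curve to the super Riemann surface $\PP^{1|1}$, whose superconformal structure provides an extension of the resultant. This extension has no poles, and Berezin integration over $\eta$ lowers its weight by $1$. Summing over differentials with periods in a lattice of rank four adds weight $2$. The case $\ell=1$ would require an even unimodular positive definite lattice of rank four, which does not exist. We do not settle whether $\Mb_g$ itself has positive geometric genus.

Several ingredients are classical. Theta series with pluriharmonic coefficients were used by Freitag and Weissauer to construct forms on Siegel modular varieties; see \cite{Wei83,Fre91}. In genus two our series reduce to the quaternary theta series of Yoshida \cite{Yos80,BSP97}. Polynomials on the Hodge bundle are used as modular forms in \cite{GK23}. Our odd correction to the resultant is built from the Wahl map \cite{Wah87}. We prove nonvanishing by degenerating to graph curves \cite{BE91}, where the Berezin integral becomes a sum of the kind studied in \cite{MV02}.

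The required facts about the Mumford form and theta series are collected in \cref{prelim}. In \cref{resultant section}, we define the superconformal resultant, show that it is a polynomial in \cref{polynomial}, and describe it at the boundary in \cref{boundary,graph value}. The main results are in \cref{forms section}: the forms are shown to be holomorphic in \cref{extension}, and nonzero in \cref{level three,level two,spin}. \Cref{classical} compares the construction with the known one in genus two, and the other appendices contain technical proofs.

\section{Preliminaries on the Mumford form and theta series}\label{prelim}

The material in this section is standard. Our sources are \cite[Chapter XIII]{ACG11} and \cite{Del87} for line bundles on $\Mb_g$, and \cite{And87,Fre91} for theta series. We work over $\CC$ and assume $g\geq3$.

\subsection{The Mumford form and the classical resultant}

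Let $\pi\colon X\to\Mb_g$ be the universal stable curve and $\omega$ its relative dualizing sheaf. Set $E=\pi_*\omega$ and $\lambda=\det E$, and let $\T$ be the tangent sheaf of $\Mb_g$. The sheaf $\pi_*\omega^2$ is dual to $\T(-\log\delta)$, and its subsheaf of sections vanishing at the nodes is dual to $\T$.

\begin{thm}[\cite{Mum77,HM82,Del87}]
There are isomorphisms
\begin{align*}
K_{\Mb_g}\cong\lambda^{13}(-2\delta), && \langle\omega,\omega\rangle\cong\lambda^{12}(-\delta),
\end{align*}
where $\langle\,,\rangle$ is the Deligne pairing.
\end{thm}

The Mumford form $\mu$ is the corresponding trivializing section of $K_{\Mb_g}(2\delta)\otimes\lambda^{-13}$.

We write $p=(p_1,p_2)$ for a point of the total space of $E\oplus E$. Outside a subset of codimension two, $p_1$ vanishes identically on no component of the curve. There its divisor $Z$ is finite and flat over the base, and $\langle\omega,\omega\rangle$ is canonically the norm $\Nm_Z\omega$.

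\begin{defn}
The \emph{resultant} $\Res(p)$ is the section of $\lambda^{12}(-\delta)$ on the total space of $E\oplus E$ which extends $\Nm_Z(p_2)$.
\end{defn}

For a smooth curve, $\Res$ is a polynomial of degree $2g-2$ in $p_2$ which vanishes exactly when $p_1$ and $p_2$ have a common zero. This zero set is stable under $\GL_2(\CC)$, so
\begin{align}\label{res equivariance}
\Res(\gamma p)=(\det\gamma)^{2g-2}\Res(p), && \gamma\in\GL_2(\CC).
\end{align}

\subsection{Theta series}\label{theta subsection}

By a \emph{lattice of level $\ell$} we mean an even positive definite lattice $L$ of rank four and square determinant such that $\ell(x,x)\in2\ZZ$ for all $x$ in the dual lattice $L^*$. For $\nu\in(L^*/L)^g$, $z\in(L\otimes\CC)^g$, and $\tau$ in the Siegel upper half space, set
\begin{align*}
\theta_\nu(\tau,z)=\sum_{v\in\nu+L^g}e^{\pi i\tau(v,v)+2\pi i\sum_a(v_a,z_a)}, && \tau(v,v)=\sum_{a,b}\tau_{ab}(v_a,v_b).
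\end{align*}

\begin{thm}[see {\cite[Section 1.3]{And87}}, {\cite[Chapter II]{Fre91}}]\label{transformation}
Let $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Sp_{2g}(\ZZ)$ and $J=C\tau+D$. There is a constant matrix $U(\gamma)$ such that
\begin{align*}
\theta_\nu(\gamma\tau,{}^tJ^{-1}z)=(\det J)^2\,e^{\pi i\sum_{a,b}(J^{-1}C)_{ab}(z_a,z_b)}\sum_{\nu'}U(\gamma)_{\nu\nu'}\,\theta_{\nu'}(\tau,z).
\end{align*}
If $\gamma\equiv1\bmod\ell$, then $U(\gamma)$ is the identity.
\end{thm}

Fix vectors $\xi_1,\xi_2\in L\otimes\CC$ which span a totally isotropic plane. We regard them also as linear forms, and write
\begin{align*}
[x,y]=\xi_1(x)\xi_2(y)-\xi_2(x)\xi_1(y).
\end{align*}
A \emph{marking} of a smooth curve is a symplectic basis of its integral homology. It determines normalized differentials $\omega_1,\dots,\omega_g$ and a period matrix $\tau$.

\begin{defn}
For a marked curve and a polynomial $P$ on the fiber of $E\oplus E$, define
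\begin{align*}
\vartheta_\nu(P)=\sum_{v\in\nu+L^g}P(p_v)\,e^{\pi i\tau(v,v)}\;(\omega_1\wedge\dots\wedge\omega_g)^{2}, &&
p_v=\Big(\sum_a\xi_1(v_a)\omega_a,\ \sum_a\xi_2(v_a)\omega_a\Big).
\end{align*}
\end{defn}

\begin{lem}\label{theta lemma}
A change of marking transforms the functionals $\vartheta_\nu$ by a constant matrix, which is the identity if the marking is unchanged modulo $\ell$.
\end{lem}
\begin{proof}
Restrict $\theta_\nu$ to those $z$ with all $z_a$ in the plane spanned by $\xi_1,\xi_2$. The exponential factor in \cref{transformation} is then $1$. So, up to the matrix $U$, the restrictions are $\lambda^2$-valued functions on $E^\vee\oplus E^\vee$ independent of the marking. Now apply the differential operator $P(\partial/2\pi i)$ at the origin.
\end{proof}

\section{The superconformal resultant}\label{resultant section}

We have not found the object defined in this section in the literature. For the superconformal structure of $\PP^{1|1}$, which motivates the definition but is not needed in the proofs, see \cite[Section 3.1]{Max22}.

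\subsection{Definition}

Let $C$ be a stable curve. Let $\eta$ be the general odd section of $\omega_C$, that is, a combination of a basis of $H^0(C,\omega_C)$ with independent anticommuting coefficients. Likewise let $\beta$ be the general odd section of $\omega_C^2$. Write $\eta=f\sigma$ for a local generator $\sigma$ of $\omega_C$ with dual vector field $D$, and set
\begin{align*}
\partial\eta\,\eta=(Df)f\,\sigma^3.
\end{align*}
Since $f^2=0$, this is independent of $\sigma$ and defines a section of $\omega_C^3$.

Suppose that $p_1,p_2$ have no common zero and that $p_1$ does not vanish at any node. For a section $c$ of $\omega_C^3$, set
\begin{align*}
\epsilon_p(c)=\sum_{p_1(x)=0}\res_x\frac{c}{p_1p_2}.
\end{align*}
This is a contour integral, so it is holomorphic in families.

\begin{defn}\label{main def}
The \emph{superconformal resultant} is
\begin{align*}
\mathcal{R}(p\,|\,\eta,\beta)=\Res(p)\,\exp\epsilon_p\big(\partial\eta\,\eta+\beta\eta\big).
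\end{align*}
For $0\leq r\leq g-2$ with $r\equiv g\bmod2$, let $R_r(p)$ be the part of the Berezin integral $\int\mathcal{R}\,d\eta$ which has degree $r$ in $\beta$.
\end{defn}

The Berezin integral extracts the component in $\Lambda^gE^\vee=\lambda^{-1}$. Thus over $\M_g$ the values of $R_r$ lie in $\lambda^{11}\otimes\Lambda^r\T$.

\begin{thm}\label{polynomial}
Over $\M_g$, the section $R_r$ extends holomorphically to all of $E\oplus E$. It is a polynomial on each fiber, and
\begin{align}\label{R equivariance}
R_r(\gamma p)=(\det\gamma)^dR_r(p), && d=\frac{3g-4-r}{2}.
\end{align}
\end{thm}
\begin{proof}
By the residue theorem, $\epsilon_p$ changes sign when $p_1$ and $p_2$ are exchanged. It is unchanged when a multiple of $p_1$ is added to $p_2$; this is clear if $p_1$ has simple zeros, and follows in general by continuity. Hence $\epsilon_{\gamma p}=(\det\gamma)^{-1}\epsilon_p$. The term $R_r$ contains $\frac{g-r}{2}+r$ factors $\epsilon_p$, so \cref{R equivariance} follows from \cref{res equivariance}.

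Suppose $p_1$ has simple zeros $x_1,\dots,x_{2g-2}$. In local coordinates at these points,
\begin{align*}
\epsilon_p(\partial\eta\,\eta+\beta\eta)=\sum_j\frac{u_j}{p_2(x_j)}, && u_j=\frac{\big(\eta'(x_j)+\beta(x_j)\big)\,\eta(x_j)}{p_1'(x_j)}.
\end{align*}
Each $u_j$ is even and divisible by the odd element $\eta(x_j)$, so $u_j^2=0$. In the corresponding frame of $\Nm_Z\omega$ we have $\Res(p)=\prod_jp_2(x_j)$, and therefore
\begin{align}\label{product formula}
\mathcal{R}=\prod_j\big(p_2(x_j)+u_j\big).
\end{align}
This is holomorphic whether or not $p_2$ vanishes at some $x_j$. By \cref{R equivariance}, $R_r$ is also holomorphic wherever $p_2$ has simple zeros. A general differential on any curve has simple zeros, so the remaining set has codimension at least two, and Hartogs' theorem applies. A homogeneous entire function is a polynomial.
\end{proof}

To explain the name, consider the map $z|\zeta=(p_1/p_2)|(\eta/p_2)$ to $\PP^{1|1}$. The form $dz-\zeta d\zeta$, which defines the superconformal structure, pulls back to $(p_2\,\partial p_1-p_1\,\partial p_2+\partial\eta\,\eta)/p_2^2$. For $\beta=0$, the factors in \cref{product formula} are the values of this numerator divided by $\partial p_1$.

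\subsection{Behavior at the boundary}

Consider a small polydisc in $\Mb_g$ around a curve with exactly one node. Let $E_0\subseteq E$ be the subbundle of differentials whose period on the vanishing cycle is zero. If the node is separating, then $E_0=E$.

\begin{prop}\label{boundary}
Over such a polydisc, the following hold.
\begin{enumerate}[(a)]
\item On $E\oplus E$, $R_r$ is a holomorphic section of $\lambda^{11}(-\delta)\otimes\Lambda^r\T(-\log\delta)$.
\item On $E_0\oplus E_0$, $R_r$ is a holomorphic section of $\lambda^{11}(-2\delta)\otimes\Lambda^r\T$.
\end{enumerate}
\end{prop}
\begin{proof}
See \cref{boundary proof}.
\end{proof}

By Hartogs' theorem, statement (a) holds over all of $\Mb_g$. The value of $R_r$ at a stable curve will always mean its value in the bundle of (a).

\subsection{Values on graph curves}

By a \emph{graph} $\Gamma$ we mean a connected trivalent graph whose edges are colored by $\ZZ/3$, with all three colors present at each vertex. Multiple edges are allowed. Such a graph has no loops or bridges. Its genus is its first Betti number.

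A \emph{flow} assigns a value to each oriented edge, changes sign with the orientation, and has outgoing values with sum zero at each vertex. Let $C_\Gamma$ be the stable curve with rational components and dual graph $\Gamma$. Periods around the nodes identify $H^0(C_\Gamma,\omega)$ with the space of complex flows. Denoting the outgoing values at a vertex $w$ along the edges of colors $0$ and $1$ by superscripts, we set
\begin{align*}
[p]_w=p_1^0\,p_2^1-p_1^1\,p_2^0, && [\eta]_w=\eta^0\eta^1.
\end{align*}
Both expressions are invariant under a cyclic shift of the colors.

\begin{prop}\label{graph value}
At the curve $C_\Gamma$, the following hold.
\begin{enumerate}[(a)]
\item If $g$ is even, then up to a nonzero constant independent of $p$,
\begin{align*}
R_0(p)=\int\prod_w\big([p]_w+[\eta]_w\big)\,d\eta.
\end{align*}
\item Suppose that all $[p]_w$ are nonzero and that the skew form $\Omega_p=\sum_w[\eta]_w/[p]_w$ has rank at least $g-r$. Then $R_r(p)\neq0$.
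\end{enumerate}
\end{prop}
\begin{proof}
The sheaf $\omega$ has degree one on each component, so $p_1$ and $p_2$ have no common zero exactly when all $[p]_w\neq0$. This holds for general $p$, since any two edges at a vertex lie on a cycle. For such $p$, \cref{R equivariance} allows us to assume that $p_1$ does not vanish at any node.

The value of $p_2$ at the zero of $p_1$ on the component $w$ is a multiple of $[p]_w$. So $\Res(p)/\prod_w[p]_w$ is nonzero and independent of $p_2$. By \cref{res equivariance} it is also independent of $p_1$. On the component $w$, write $\eta=\alpha_1p_1+\alpha_2p_2$ with odd constants $\alpha_1,\alpha_2$. Then
\begin{align*}
\frac{\partial\eta\,\eta}{p_1p_2}=\alpha_1\alpha_2\;d\log\frac{p_1}{p_2}, && [\eta]_w=\alpha_1\alpha_2\,[p]_w.
\end{align*}
Hence $\epsilon_p(\partial\eta\,\eta)=\Omega_p$. Since $[\eta]_w^2=0$, this proves (a).

For (b), let $P$ be the plane spanned by $p_1,p_2$. Consider the map
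\begin{align*}
\iota\colon H^0(\omega)\to H^0(\omega^2)^\vee=H^1(\omega^{-1}), && \iota(\alpha)(b)=\epsilon_p(b\alpha).
\end{align*}
Up to sign, it is the connecting map of the Koszul sequence $0\to\omega^{-1}\to\mathcal{O}^{\oplus2}\to\omega\to0$ of $p$. So its kernel is $P$. Since $\Omega_p(p_1,p_2)=2g-2\neq0$, we have an orthogonal decomposition $H^0(\omega)=P\oplus P'$, and the restriction $\Omega'$ of $\Omega_p$ to $P'$ has rank at least $g-r-2$. The factor $\epsilon_p(\beta\eta)$ involves only the coordinates of $\eta$ along $P'$. Therefore $R_r(p)$ is a nonzero multiple of the image under $\Lambda^r\iota$ of the nonzero element
\begin{align*}
(\Omega')^{(g-r-2)/2}\in\Lambda^{g-2-r}(P')^\vee\cong\Lambda^rP'.
\end{align*}
Since $\iota$ is injective on $P'$, this image is nonzero.
\end{proof}

We will build graphs by the following operation. Label the vertices of $K_{3,3}$ by $B_m$ and $W_m$ for $m\in\ZZ/3$, and give the edge $B_mW_{m+c}$ the color $c$.

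\begin{defn}
To \emph{expand} a vertex $w$ of a graph is to replace it by $K_{3,3}$ with $B_0$ removed, joining the three loose edges according to color.
\end{defn}

Expansion raises the genus by two. The flows on the new graph map onto the flows on the old one with a two-dimensional kernel.

\begin{lem}\label{expansion}
Let $X_u,Y_u$ be numbers attached to the five new vertices. With a suitable normalization, Berezin integration along this kernel sends $\prod_u(X_u+Y_u[\eta]_u)$ to $X+Y[\eta]_w$, where
\begin{align*}
X&=(X_{B_1}Y_{B_2}+Y_{B_1}X_{B_2})\,X_{W_0}X_{W_1}X_{W_2},\\
Y&=Y_{B_1}Y_{B_2}\,X_{W_0}X_{W_1}X_{W_2}-X_{B_1}X_{B_2}\sum_mX_{W_m}Y_{W_{m+1}}Y_{W_{m+2}}.
\end{align*}
\end{lem}
\begin{proof}
We compute in $K_{3,3}$, where $[\eta]_w$ becomes $[\eta]_{B_0}$. If $\eta_{mn}$ is the flow from $B_m$ to $W_n$, then $[\eta]_{B_m}=\eta_{m0}\eta_{m1}$ and $[\eta]_{W_n}=\eta_{1n}\eta_{0n}$. Let $V=\eta_{00}\eta_{01}\eta_{10}\eta_{11}$. For $m\neq n$ we find $[\eta]_{B_m}[\eta]_{B_n}=V$ and $[\eta]_{W_m}[\eta]_{W_n}=-V$; it suffices to check one pair, by the rotation of order three. Finally $[\eta]_{B_m}[\eta]_{W_n}=0$ for all $m,n$, because both factors are divisible by $\eta_{mn}$. Normalize the integral of $V$ to be $[\eta]_{B_0}$. Then $[\eta]_{B_1}$ and $[\eta]_{B_2}$ integrate to $1$, each $[\eta]_{W_n}$ integrates to $0$, and the formulas follow.
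\end{proof}

\section{Holomorphic forms via the superconformal resultant}\label{forms section}

We now contract the theta series with $R_r$. For the corresponding construction in genus two, see \cref{classical}.

\subsection{Definition of the forms}

Let $L$ be a lattice of level $\ell$, and let $k$ be odd with $2g-1\leq k\leq3g-3$. Then $r=3g-3-k$ is as in \cref{main def}, and $d=(k-1)/2$.

\begin{defn}
Define $\Theta^k_\nu=\mu\cdot\vartheta_\nu(R_r)$.
\end{defn}

By \cref{theta lemma,polynomial}, this is a holomorphic section of $K\otimes\Lambda^r\T=\Omega^k$ on $\M_g[\ell]$.

\begin{thm}\label{extension}
The form $\Theta^k_\nu$ extends to a holomorphic $k$-form on $M_g[\ell]$.
\end{thm}
\begin{proof}
Let $S$ be a small polydisc around any point of $\Mb_g$. Let $S'\to S$ be obtained by taking an $\ell$-th root of the equation of each branch of $\delta$. The level structure has trivial monodromy on the complement of the boundary in $S'$. We claim that the pullback of $\Theta^k_\nu$ is holomorphic on $S'$. By Hartogs' theorem, it suffices to treat a curve with one node, where $\delta=\{q=0\}$. By \cref{theta lemma}, we may use any marking, provided we treat all $\nu$.

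If the node is separating, then $\tau$ is holomorphic on $S$ and the $\omega_a$ form a frame of $E$. The claim follows from \cref{boundary}(b).

If the node is nonseparating, take the vanishing cycle as the first $A$-cycle. The $\omega_a$ again form a frame of $E$, and $\tau$ is holomorphic apart from a term $\frac{1}{2\pi i}\log q$ in $\tau_{11}$ \cite[Chapter III]{Fay73}. So the term of $\Theta^k_\nu$ indexed by $v$ contains the factor $q^{(v_1,v_1)/2}$. If $v_1=0$, then $p_v\in E_0\oplus E_0$, and the term is a holomorphic form by \cref{boundary}(b). If $v_1\neq0$, then by \cref{boundary}(a) the term is a positive power of $q^{1/\ell}$ times a section of
\begin{align*}
K(\delta)\otimes\Lambda^r\T(-\log\delta)=\Omega^k(\log\delta),
\end{align*}
so it is holomorphic on $S'$. The series converges locally uniformly, because its coefficients are polynomial in $v$. This proves the claim.

The maps from the polydiscs $S'$ to the normalization of the coarse space of $\Mb_g$ in $\M_g[\ell]$ are finite onto open sets which cover it. A form on a dense Zariski open subset of a manifold extends holomorphically if its pullback under a proper, surjective, generically finite map of manifolds does, as one sees by taking the trace. So $\Theta^k_\nu$ extends to a resolution of this normalization. Holomorphic forms are birational invariants of smooth projective varieties.
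\end{proof}

\subsection{The leading term at a graph curve}

Draw a graph $\Gamma$ of genus $g$ in the plane, allowing edges to cross. Choose a marking near $C_\Gamma$ whose $A$-cycles span the same group as the vanishing cycles. It identifies $(L^*)^g$ with the $L^*$-valued flows $v=(v_e)$, and $\tau$ with a bilinear form on flows.

\begin{lem}\label{periods}
There are such a marking and local coordinates $q_e$ at $C_\Gamma$, indexed by the edges and defining the branches of $\delta$, for which
\begin{align*}
\tau(\alpha,\alpha')=\frac1{2\pi i}\sum_e\alpha_e\alpha'_e\log q_e+\frac12\sum_{\{e,f\}}(\alpha_e\alpha'_f+\alpha_f\alpha'_e)+O(q).
\end{align*}
The second sum is over the crossings of the drawing.
\end{lem}
\begin{proof}
See \cref{periods proof}.
\end{proof}

Fix positive integers $n_e$. Call a flow $v\in\nu+L^g$ \emph{minimal} if it minimizes $\sum_en_e(v_e,v_e)$ in this coset.

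\begin{prop}\label{leading}
With $R_r$ evaluated at $C_\Gamma$, the form $\Theta^k_\nu$ is nonzero if
\begin{align}\label{leading sum}
\sum_{v\text{ minimal}}R_r(p_v)\prod_{\{e,f\}}e^{\pi i(v_e,v_f)}\neq0.
\end{align}
\end{prop}
\begin{proof}
Restrict to the arc $q_e=s^{n_e}$ with $s>0$, and use a frame of the bundle in \cref{boundary}(a). The term of $\vartheta_\nu(R_r)$ indexed by $v$ is $s^{\sum n_e(v_e,v_e)/2}$ times a function of $s$ which tends to the summand in \cref{leading sum}. The exponent is a positive definite quadratic form in $v$. So after division by the lowest power of $s$, the series tends to \cref{leading sum} by dominated convergence.
\end{proof}

\subsection{Level at least three}

By a \emph{bubble} we mean two vertices joined by two edges. A bubble can be inserted into any edge of a graph, which raises the genus by one.

\begin{lem}\label{good graphs}
For every $g\geq6$ there is a bipartite graph of genus $g$ with the following properties.
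\begin{enumerate}[(a)]
\item The edges of colors $0$ and $2$ form a single cycle, and so do those of colors $1$ and $2$.
\item Let $z=(z_1,z_2)$ be the pair of flows whose values on the colors $0,1,2$, oriented from black to white, are $(1,0,-1)$ and $(0,1,-1)$. Then $\Omega_z$ has rank $2\lfloor g/2\rfloor$.
\end{enumerate}
\end{lem}
\begin{proof}
Begin with the theta graph, which has two vertices and genus two. Expansion preserves bipartiteness and property (a). At every vertex $[z]_w=1$, so for even $g$ we need $\int\prod_w(1+[\eta]_w)\,d\eta\neq0$.

Record the factor $X+Y[\eta]_w$ as $(X,Y)$. By \cref{expansion}, an expansion in which $W_0$ carries $(1,y)$ and the other vertices carry $(1,1)$ yields $2(1,-y)$. So $n\geq0$ nested expansions yield a nonzero multiple of $(1,\pm1)$. An expansion in which $B_1$ carries $(1,-1)$ and the other vertices carry $(1,1)$ yields $(0,-4)$. So two nested expansions can also yield a nonzero multiple of $(0,1)$. Apply the first procedure to one vertex of the theta graph and the second to the other. The two vertices have the same $[\eta]_w$, so the integral is nonzero. The genus is $6+2n$.

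For odd $g$, insert a bubble into an edge of color $2$ of the graph of genus $g-1$. This preserves bipartiteness and (a). On the hyperplane of flows which vanish on one edge of the bubble, the new form $\Omega_z$ restricts to the old one.
\end{proof}

\begin{lem}\label{good lattices}
Let $\ell=4$ or let $\ell\geq5$ be prime. There are a lattice $L$ of level $\ell$ and linearly independent $x,y\in L^*$, each of which is the unique shortest vector in its coset modulo $L$.
\end{lem}
\begin{proof}
Call $(x,x)$ the norm of $x$. By the triangle inequality, it suffices that the norms of $x$ and $y$ be less than a quarter of the minimal norm of $L$. For $\ell=4$, take $D_4$ with its form doubled. It has minimal norm $4$, and its dual is spanned by vectors of norm $1/2$.

For prime $\ell$ we find vectors of norm less than $1/2$. If $\ell\equiv3\bmod4$, take the sum of two copies of the lattice with Gram matrix $\left(\begin{smallmatrix}2&1\\1&(\ell+1)/2\end{smallmatrix}\right)$. The dual of each copy has a vector of norm $2/\ell$.

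If $\ell\equiv1\bmod4$, take a maximal order in the definite quaternion algebra of discriminant $\ell$, with its trace form. It has level $\ell$ and determinant $\ell^2$. The successive minima $m_j$ of the norm on $L^*$ lie in $\frac2\ell\ZZ$, and $m_1m_2m_3m_4\leq4/\ell^2$ by Minkowski's inequality. Hence $m_2^3\leq2/\ell$. This gives $m_2<1/2$ for $\ell\geq17$, $m_2\leq6/13$ for $\ell=13$, and $m_2\leq2/5$ for $\ell=5$.
\end{proof}

\begin{thm}\label{level three}
Let $g\geq6$ and $\ell\geq3$. Then $H^0(M_g[\ell],\Omega^k)\neq0$ for every odd $k$ with $2g-1\leq k\leq3g-3$.
\end{thm}
\begin{proof}
Forms pull back to higher levels, so we may assume that $\ell$ is $4$ or an odd prime. Take the graph of \cref{good graphs}. By \cref{graph value}(b), $R_r(z)\neq0$. For $x,y\in L^*$ and $v=xz_1+yz_2$, \cref{R equivariance} gives
\begin{align*}
R_r(p_v)=[x,y]^d\,R_r(z).
\end{align*}
Suppose $x$ and $y$ are shortest in their cosets, and let $\nu$ be the class of $v$. Take $n_e=1$ on the edges of color $2$ and $n_e$ very large on the others. Then every minimal flow takes shortest values on all edges of colors $0$ and $1$, and these values determine it.

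For $\ell\neq3$, take $L,x,y$ from \cref{good lattices}. Then $v$ is the only minimal flow. The Pl\"ucker vectors of the isotropic planes span $\Lambda^2(L\otimes\CC)$, so we can choose $\xi_1,\xi_2$ with $[x,y]\neq0$. Now apply \cref{leading}.

For $\ell=3$, take $L=A_2\oplus A_2$. Identify $L^*$ with $\ZZ[e^{2\pi i/3}]^2\subset\CC^2$, up to scale, and take $x=(1,0)$ and $y=(0,1)$. The shortest vectors in their cosets are $ax$ and $by$ with $a^3=b^3=1$. By \cref{good graphs}(a), the minimal flows are exactly the nine flows $axz_1+byz_2$. They differ by isometries, so they have the same crossing factor. In the coordinates $s_1,s_2$ of $\CC^2$, the forms $\xi_1=s_1+\bar s_2$ and $\xi_2=s_2-\bar s_1$ span an isotropic plane, and $[ax,by]=ab+\overline{ab}$. So \cref{leading sum} is a nonzero multiple of $2^d+2(-1)^d$, which is nonzero since $d\geq2$.
\end{proof}

\subsection{Level two and spin curves}

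For level two we take $L=D_4$. Then $L^*$ is the ring of Hurwitz quaternions with $(x,x)=x\bar x$, and $L^*/L$ is the field with four elements. Let
\begin{align*}
Q=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}, && \varrho=\tfrac12(-1+\qi+\qj+\qk).
\end{align*}
The shortest vectors in the three nonzero cosets are the sets of units $\varrho^cQ$ for $c\in\ZZ/3$.

Given a graph, let $\nu$ take the value $\varrho^c\bmod L$ on the edges of color $c$, and let all $n_e=1$. A \emph{unit flow} is a flow with values in $\varrho^cQ$ on the edges of color $c$. When unit flows exist, they are exactly the minimal flows. They are no longer all related by isometries, so the sum \cref{leading sum} has to be evaluated.

The outgoing values of a unit flow at a vertex are $x,\rho x,\rho^2x$, where $x\in Q$ and $\rho$ is one of the four units $\varrho,\varrho\qi,\varrho\qj,\varrho\qk$ of order three in $\varrho Q$. We call $\rho$ the \emph{type} of the vertex.

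\begin{lem}\label{unit flows}
\leavevmode
\begin{enumerate}[(a)]
\item There are twelve unit flows on $K_4$ with a given value on one edge. In each of them the four vertices have distinct types, and the twelve assignments of types form an orbit of the alternating group $A_4$.
\item There are seven unit flows on $K_{3,3}$ with given values at $B_0$, say of type $\rho$.
\begin{itemize}
\item In one of them, all vertices have type $\rho$.
\item In three of them, all $B_m$ have type $\rho$, and the $W_m$ have the three other types.
\item For each $\rho'\neq\rho$, there is one in which all $W_m$ have type $\rho'$, and the $B_m$ have the three other types.
\end{itemize}
The values on the edges of color $0$ agree up to sign in the first flow, and are pairwise orthogonal in the other six.
\end{enumerate}
\end{lem}
\begin{proof}
See \cref{flows proof}.
\end{proof}

Identify $L\otimes\CC$ with the algebra of $2\times2$ matrices, and let $\xi_1,\xi_2$ be the entries of the first row. They span an isotropic plane, and $[x,y]=\chi(y\bar x)$, where $\chi$ is the upper right entry. So at a vertex $w$ of type $\rho$ we have $[p_v]_w=\chi(\rho)$. As the identification varies, $\chi$ runs over all nonzero linear forms with $\chi(1)=0$ and $\chi(\qi)^2+\chi(\qj)^2+\chi(\qk)^2=0$. Equivalently, the four numbers $t=\chi(\rho)$ form any nonzero quadruple with $\sum t=\sum t^2=0$. They are then the roots of a polynomial $t^4-at+b$, and
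\begin{align}\label{power sums}
\sum t=\sum t^2=0, && \sum t^3=3a, && \sum t^4=-4b.
\end{align}
We choose $\chi$ so that $ab\neq0$.

\begin{thm}\label{level two}
Let $g\geq16$ be even. Then $M_g[2]$ has positive geometric genus. Consequently, so does $M_g[\ell]$ for every $\ell\geq2$.
\end{thm}
\begin{proof}
The second statement follows from the first and \cref{level three}. By \cref{graph value}(a) and \cref{leading}, it suffices to find a graph of genus $g$ for which
\begin{align*}
I(\Gamma)=\sum_{\text{unit flows}}\ \prod_{\{e,f\}}e^{\pi i(v_e,v_f)}\int\prod_w\big(t_w+[\eta]_w\big)\,d\eta
\end{align*}
is nonzero, where $t_w$ is the value of $\chi$ on the type of $w$. We will expand some vertices of a planar graph. Each expansion is drawn with a single crossing, between $B_1W_1$ and $B_2W_2$.

\emph{An expanded vertex.} Suppose that the vertex $w$ to be expanded has $t_w=t$. \Cref{expansion} and \cref{unit flows}(b) give the following contributions, where $s$ runs over the three other roots.
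\begin{center}
\begin{tabular}{l|c|c|c}
flows & crossing factor & $X$ & $Y$\\\hline
all types equal (one flow) & $-1$ & $2t^4$ & $-2t^3$\\
$B_m$ of equal type (three flows) & $+1$ & $2b$ & $a$\\
$W_m$ of equal type (one for each $s$) & $+1$ & $-(s+t)s^3$ & $s^3-3s(s^2+st+t^2)$
\end{tabular}
\end{center}
Here we used that the three roots other than $t$ have sum $-t$ and product $a-t^3$, and that the two roots other than $s$ and $t$ have sum $-(s+t)$ and product $s^2+st+t^2$. By \cref{power sums}, the last row sums to $X=4b-3at+2t^4$ and $Y=8t^3-6a$. In total, an expanded vertex contributes the factor
\begin{align*}
\varphi(t)+\psi(t)[\eta]_w, && \varphi(t)=10b-3at, && \psi(t)=10t^3-3a.
\end{align*}
Again by \cref{power sums},
\begin{align*}
\sum\varphi(t)\psi(t)=300\,ab, && \sum\varphi(t)^2=400\,b^2.
\end{align*}

\emph{Blocks.} Next we insert blocks into an edge $e$. We sum over the unit flows inside the block with given value on $e$, and integrate over the odd flows supported inside the block. Signs below depend only on the orientation of the Berezin integral. The two vertices of a bubble have the same type, which is arbitrary, and the same $[\eta]_w$.
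\begin{enumerate}[(i)]
\item A bubble with both vertices expanded adds $5$ to the genus. Since $(\varphi+\psi[\eta]_w)^2=\varphi^2+2\varphi\psi[\eta]_w$, it contributes the odd factor $\pm600\,ab\,\eta_e$.

\item Take a bubble with both vertices expanded, and insert block (i) into one of its two edges $f$. This adds $10$ to the genus. Since $\eta_f[\eta]_w=0$, it contributes $\pm600\,ab\cdot400\,b^2$.

\item Take $K_4$ with one edge cut open. Insert block (i) into two of its edges whose values are coordinates on the internal flows, and expand $n\leq3$ of its four vertices. This adds $12+2n$ to the genus. The two odd factors annihilate every $[\eta]_w$, because only the single odd variable $\eta_e$ remains. By \cref{unit flows}(a), the product of $t_w$ over a fixed set of four, three, two, or one vertices sums over the flows to $12b$, $3a$, $0$, or $0$ respectively. So the block contributes
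\begin{align*}
\pm(600\,ab)^2\,(-3a)^n\,(12-10n)\,b.
\end{align*}
\end{enumerate}

The theta graph with both vertices expanded has genus $6$ and $I=\pm8\cdot600\,ab$. Blocks (ii) and (iii) multiply $I$ by nonzero constants and add $10$, $12$, $14$, $16$, or $18$ to the genus. Thus every even $g\geq16$ is reached.
\end{proof}

Let $\mathcal{S}_g^+$ and $\mathcal{S}_g^-$ be the moduli spaces of curves with an even and an odd theta characteristic.

\begin{cor}\label{spin}
Let $g\geq16$ be even, and let $\mathcal{S}$ be $\mathcal{S}^+_g$ if $4\mid g$ and $\mathcal{S}^-_g$ otherwise. Then $\mathcal{S}$ has an \'etale cover of degree at most two whose smooth projective models have positive geometric genus.
\end{cor}
\begin{proof}
Conjugation by $1+\qi$ is an isometry of $L$ which exchanges the cosets of $\varrho$ and $\varrho^2$. Write $\nu\mapsto\bar\nu$ for its action. The form $\Theta^{3g-3}_{\bar\nu}$ is obtained from $\Theta^{3g-3}_\nu$ by composing $\chi$ with this conjugation, which replaces the set of roots $t$ by its negative. In the previous proof, $I(\Gamma)$ is a symmetric polynomial in the roots of degree $d=\frac{3g}2-2$. Comparing leading terms, we find
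\begin{align*}
\Theta^{3g-3}_\nu+(-1)^{g/2}\,\Theta^{3g-3}_{\bar\nu}\neq0.
\end{align*}

Write $z=(z^1,\dots,z^4)$ in the basis $1,\qi,\qj,\qk$. The $4^g$ products $\prod_{j}\theta[m](\tau,z^j)$ of Riemann theta functions with half-integral characteristic $m$ form a basis of the span of the $\theta_\nu$, on which $\nu\mapsto\bar\nu$ acts by the parity of $m$. Hence one such product, with $m$ of parity $(-1)^{g/2}$, gives a nonzero form. The stabilizer of $m$ acts on $\theta[m]$ by the usual automorphy factor times an eighth root of unity \cite[Chapter V]{Igu72}. So it acts on this form by a character with values $\pm1$, and we take the cover defined by its kernel. The form is holomorphic on a smooth model by the trace argument in \cref{extension}.
\end{proof}

\appendix

\section{Summary of the analogous result in genus two}\label{classical}

This appendix is for comparison only and is not used above. In genus two, $p_1\wedge p_2$ lies in $\lambda$. Let $\chi_{10}$ be Igusa's cusp form. Up to constants,
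\begin{align*}
\Res(p)=\chi_{10}\,(p_1\wedge p_2)^2, && R_0(p)=\chi_{10}\;p_1\wedge p_2, && \mu=\frac{d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}}{\chi_{10}}.
\end{align*}
The factor $\chi_{10}$ cancels, and $\Theta^3_\nu$ is the $3$-form attached to the Siegel modular form
\begin{align*}
\sum_{v\in\nu+L^2}[v_1,v_2]\,e^{\pi i\tau(v,v)}
\end{align*}
of weight three. Such series give the Yoshida lifts of pairs of elliptic modular forms of weights $2$ and $4$ \cite{Yos80,BSP97}. In higher genus, $R_r$ plays the role of the coefficient $[v_1,v_2]$, but it depends on the curve.

\section{Proof of \cref{boundary} (vanishing at the boundary)}\label{boundary proof}

\begin{proof}
Let $q$ be the equation of $\delta$. By \cref{polynomial} and Hartogs' theorem, each statement only needs to be checked near a general point of the irreducible divisor $q=0$ in the relevant total space.

Consider (a) for a nonseparating node. At a general point, $p_1$ does not vanish at the node and has no common zero with $p_2$. So $\epsilon_p$ is holomorphic on $\pi_*\omega^3$, and (a) follows because $\Res$ is a section of $\lambda^{12}(-\delta)$. For a separating node, (a) follows from (b), since $q\,\Lambda^r\T\subseteq\Lambda^r\T(-\log\delta)$.

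We prove (b). Near the node the family is $zz'=q$, and $\omega$ has the generator $dz/z$ with dual vector field $D=z\partial_z-z'\partial_{z'}$. Sections of $E_0$ have no residue at the node, so
\begin{align*}
p_j=f_j\,\frac{dz}{z}, && f_j=a_jz+a_j'z'+O\big(|z|^2+|z'|^2\big).
\end{align*}
Up to sign, $a_j$ and $a_j'$ are the values of a holomorphic differential on the normalization at the two preimages of the node. The normalization either has genus $g-1\geq2$ or has two components of positive genus. So at a general point
\begin{align*}
a_1a_1'\neq0, && a_1a_2'-a_2a_1'\neq0,
\end{align*}
and $p_1,p_2$ have no common zero away from the node.

For small $q\neq0$, the function $f_1$ then has two zeros near the node. At each of them, the quantities $|z|$, $|z'|$, $|Df_1|$, and $|f_2|$ are all comparable to $|q|^{1/2}$. In particular $\Nm_Z(p_2)=O(q)$, so $\Res$ is a section of $\lambda^{12}(-2\delta)$.

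To obtain values in $\Lambda^r\T$, we take $\beta$ to be the general odd combination of a frame of $\T^\vee$. Then $\beta$ vanishes at the node. So does $\partial\eta\,\eta$, because $D$ does. Hence $\partial\eta\,\eta+\beta\eta=h\,(dz/z)^3$ with $h=O(|z|+|z'|)$. The two zeros near the node contribute
\begin{align*}
\frac{h}{(Df_1)\,f_2}=O\big(|q|^{-1/2}\big)
\end{align*}
to $\epsilon_p(\partial\eta\,\eta+\beta\eta)$, and the other zeros contribute a bounded amount. A single-valued holomorphic function on $q\neq0$ which is $O(|q|^{-1/2})$ has a removable singularity. So the exponential in \cref{main def} is holomorphic, and (b) follows.
\end{proof}

\section{Proof of \cref{periods} (periods near a graph curve)}\label{periods proof}

\begin{proof}
It is standard that $\tau$ minus the logarithmic term is holomorphic near $C_\Gamma$; see \cite[Chapter III]{Fay73}. We have to compute its value at $q=0$.

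The drawing gives a cyclic order at each vertex. For each vertex, take a copy of $\PP^1$ with three real points in this order, and real increasing local coordinates at these points. Glue along each edge by $zz'=-q_e$. For small $q_e>0$, the upper half planes glue to a subsurface $F$, which is a thickening of $\Gamma$ that immerses in the plane along the drawing. An integral flow $\alpha'$ defines a class $B_{\alpha'}\in H_1(F)$. Let $\omega_\alpha$ be the differential with period $\alpha_e$ on each vanishing cycle $A_e$. Cutting $B_{\alpha'}$ in the middle of each neck, we obtain
\begin{align*}
\int_{B_{\alpha'}}\omega_\alpha=\frac1{2\pi i}\sum_e\alpha_e\alpha'_e\log q_e+\sum_wh_w(\alpha,\alpha')+o(1).
\end{align*}
Here $h_w$ is a regularized integral on the component $w$, so it is a bilinear form in the values of $\alpha$ and $\alpha'$ at $w$. These values lie in a plane, and the three forms $\alpha_e\alpha'_e$ for the edges at $w$ span the symmetric forms on this plane. So the symmetric part of $\sum_wh_w$ can be removed by rescaling the $q_e$.

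Two closed curves in the plane have intersection number zero. Hence
\begin{align*}
B_\alpha\cdot B_{\alpha'}=N(\alpha,\alpha')-N(\alpha',\alpha), && N(\alpha,\alpha')=\sum_{\{e,f\}}\pm\alpha_e\alpha'_f.
\end{align*}
Adding $\sum\pm\alpha'_fA_e$ to $B_{\alpha'}$, with suitable signs, makes these classes isotropic. They then define a marking, and the period above changes by $\pm N$. The resulting $\tau$ is symmetric, so it equals its symmetric part. This is the stated formula up to the signs of the crossing terms. Those signs can be changed by adding an integral symmetric form to $\tau$, which is a change of marking.
\end{proof}

\section{Proof of \cref{unit flows} (unit flows for $D_4$)}\label{flows proof}

\begin{proof}
Let $G$ be the group of isometries $x\mapsto\alpha x\alpha'$, where $\alpha,\alpha'$ are units with $\alpha\alpha'\in Q$. It has order $96$ and preserves each set $\varrho^cQ$. It acts on types by conjugation by $\alpha$, and the stabilizer of any unit maps isomorphically onto the alternating group of the four types. So $G$ acts simply transitively on triples consisting of an element of $Q$ and two distinct types.

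The units of colors $1$ and $2$ are the vertices of the cube $\{\pm\frac12\}^4$. Along an oriented cycle of edges of these colors, a unit flow therefore describes a closed walk on this cube, with one step for each vertex. Two vertices joined by an edge of color $0$ give opposite steps. Conversely, each such walk which starts in the correct coset gives a unit flow. Steps along the same axis must alternate in sign, so the steps along one axis cannot form the pattern $s,s',-s,-s'$.

(a) For $K_4$ the steps are $s_1,s_2,-s_1,-s_2$, so $s_1$ and $s_2$ lie along different axes. This gives three flows for given values at a vertex, and twelve for a given value on an edge. If two vertices joined by an edge of color $1$ or $2$ had the same type, their steps would lie along the same axis. So their types differ. Right multiplication by $\varrho$ shifts the colors and preserves the types, so the same holds for color $0$. The statement about $A_4$ follows from the action of the stabilizer in $G$ of the given value.

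(b) For $K_{3,3}$ the steps are $s_1,s_2,s_3,-s_1,-s_2,-s_3$, so the three axes are either all equal or all different. The values at $B_0$ fix the starting point and the first step, which leaves $1+3\cdot2=7$ flows. The flow with equal axes has constant type.

To exhibit the other six, let $(u_0,u_1,u_2)=(\qi,\qk,\qj)$ and give the edge from $B_m$ to $W_{m+c}$ the value $\varrho^cu_m$. This is a flow because of the identity $\qi+\varrho\qj+\varrho^2\qk=0$ and its cyclic permutations. All $B_m$ have type $\varrho$, and $W_0,W_1,W_2$ have types $\varrho\qk,\varrho\qj,\varrho\qi$. The color-preserving automorphism $B_m\leftrightarrow W_{-m}$ gives a second flow, in which all $W_m$ have the same type. The $G$-orbit of each of these two flows contains exactly one flow with the given values at $B_0$ and with $W_0$ of a prescribed type $\rho'\neq\rho$. This accounts for the remaining six.
\end{proof}

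\begin{thebibliography}{CLPW25}

\bibitem[And87]{And87} A.~N. Andrianov. \emph{Quadratic Forms and Hecke Operators}. Springer, 1987.

\bibitem[ACG11]{ACG11} E.~Arbarello, M.~Cornalba, and P.~A. Griffiths. \emph{Geometry of Algebraic Curves, Volume II}. Springer, 2011.

\bibitem[A+24]{Are24} V.~Arena, S.~Canning, E.~Clader, R.~Haburcak, A.~Q. Li, S.~C. Mok, and C.~Tamborini. Holomorphic forms and non-tautological cycles on moduli spaces of curves. arXiv:2402.03874.

\bibitem[BG26]{BG26} B.~Bakker and S.~Grushevsky. The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$. arXiv:2612.02343.

\bibitem[BE91]{BE91} D.~Bayer and D.~Eisenbud. Graph curves. \emph{Adv. Math.}, 86:1--40, 1991.

\bibitem[BS97]{BSP97} S.~B\"ocherer and R.~Schulze-Pillot. Siegel modular forms and theta series attached to quaternion algebras II. \emph{Nagoya Math. J.}, 147:71--106, 1997.

\bibitem[CLPW25]{CLPW25} S.~Canning, H.~Larson, S.~Payne, and T.~Willwacher. FA-modules of holomorphic forms on $\overline{\mathcal M}_{g,n}$. arXiv:2509.08774.

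\bibitem[CH26]{CH26} Y.~Chen and W.~Hu. Chow groups and odd homology of Chow varieties of space curves. arXiv:2611.35779.

\bibitem[Del87]{Del87} P.~Deligne. Le d\'eterminant de la cohomologie. \emph{Contemp. Math.}, 67:93--177, 1987.

\bibitem[Far26]{Far26} G.~Farkas. Non-abelian Brill-Noether divisors and the Kodaira dimension of $\overline{\mathcal M}_{19}$ and $\overline{\mathcal M}_{20}$. arXiv:2612.45211.

\bibitem[FNPT22]{FNPT22} F.~F. Favale, J.~C. Naranjo, G.~P. Pirola, and S.~Torelli. Holomorphic 1-forms on some coverings of the moduli space of curves. arXiv:2210.07125.

\bibitem[Fay73]{Fay73} J.~D. Fay. \emph{Theta Functions on Riemann Surfaces}. Lecture Notes in Math. 352. Springer, 1973.

\bibitem[Fre91]{Fre91} E.~Freitag. \emph{Singular Modular Forms and Theta Relations}. Lecture Notes in Math. 1487. Springer, 1991.

\bibitem[GK23]{GK23} G.~van der Geer and A.~Kouvidakis. Effective divisors on projectivized Hodge bundles and modular forms. arXiv:2302.00329.

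\bibitem[HM82]{HM82} J.~Harris and D.~Mumford. On the Kodaira dimension of the moduli space of curves. \emph{Invent. Math.}, 67:23--88, 1982.

\bibitem[Igu72]{Igu72} J.~Igusa. \emph{Theta Functions}. Springer, 1972.

\bibitem[Man86]{Man86} Yu.~I. Manin. Critical dimensions of string theories and the dualizing sheaf on the moduli space of (super) curves. \emph{Funct. Anal. Appl.}, 20:244--246, 1986.

\bibitem[MV02]{MV02} G.~Masbaum and A.~Vaintrob. A new matrix-tree theorem. \emph{Int. Math. Res. Not.}, 2002(27):1397--1426.

\bibitem[Max22]{Max22} K.~A. Maxwell. The super Mumford form and Sato Grassmannian. arXiv:2002.06625.

\bibitem[Mum77]{Mum77} D.~Mumford. Stability of projective varieties. \emph{Enseign. Math.}, 23:39--110, 1977.

\bibitem[Wah87]{Wah87} J.~Wahl. The Jacobian algebra of a graded Gorenstein singularity. \emph{Duke Math. J.}, 55:843--871, 1987.

\bibitem[Wei83]{Wei83} R.~Weissauer. Vektorwertige Siegelsche Modulformen kleinen Gewichtes. \emph{J. Reine Angew. Math.}, 343:184--202, 1983.

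\bibitem[Yos80]{Yos80} H.~Yoshida. Siegel's modular forms and the arithmetic of quadratic forms. \emph{Invent. Math.}, 60:193--248, 1980.

\end{thebibliography}

\end{document}
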